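\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Extinction rates and profiles for the porous medium equation with strong absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The behavior near the extinction time $T$ of non-negative bounded solutions to
$$
\partial_t u=\Delta u^m-u^q,\qquad (t,x)\in(0,\infty)\times\real^N,
$$
is determined for all $m>1$, $q\in(0,1)$ and $N\geq1$, with no symmetry or monotonicity assumption. We prove that $\|u(t)\|_\infty\sim[(1-q)(T-t)]^{1/(1-q)}$, with an optimal error. At every extinction point $a$ of a solution which is not constant in space, there are an even integer $k\geq2$ and a non-negative homogeneous polynomial $P\not\equiv0$ of degree $k$ such that
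$$
\lim_{t\to T}(T-t)^{-1/(1-q)}u\big(t,a+(T-t)^{1/k}\xi\big)=\big[(1-q)(1-P(\xi))_+\big]^{1/(1-q)}.
$$
Conversely, every such polynomial occurs. Moreover, the extinction set is rectifiable with locally finite $(N-1)$-dimensional measure, and single-point extinction with an ellipsoidal profile is stable. The extinction behavior was previously described only for $m+q=2$.
\end{abstract}

\section{Introduction and main results}

The aim of this paper is to describe how solutions to the porous medium equation with strong absorption
\begin{equation}\label{eq1}
\partial_tu-\Delta u^m+u^q=0,\qquad (t,x)\in(0,\infty)\times\real^N,
\end{equation}
vanish, in the whole range of exponents
\begin{equation}\label{range}
m>1,\qquad q\in(0,1),\qquad N\geq1.
\end{equation}
The initial condition $u_0\not\equiv0$ belongs to the set $L^\infty_+(\real^N)$ of non-negative bounded functions. Comparison with the differential equation $u'=-u^q$ shows that there is a first time $T\in(0,\infty)$, the \emph{extinction time}, at which $u(T)\equiv0$ \cite{Ka74}. If $u_0$ tends to zero at infinity, then the support of $u(t)$ is compact for $t>0$ \cite{EK79}, so that extinction is the collapse of a free boundary. One would like to know at which rate, with which shape and on which set this collapse takes place.

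These questions have been studied in detail for linear diffusion $m=1$, starting with Friedman and Herrero \cite{FH87}. In dimension $N=1$, extinction at finitely many points is proved in \cite{CMM95}, and the possible profiles are found by Herrero and Vel\'azquez \cite{HV92}, the main one involving a logarithmic correction. For fast diffusion, self-similar extinction and optimal rates are obtained in \cite{FV01,IL18}.

Much less is known in the range \eqref{range}. Grundy \cite{Gr92} derived formal matched expansions in dimension $N=1$. Galaktionov and V\'azquez \cite{GV94} treated the case $m+q=2$ and showed that the diffusion disappears from the limit problem, a phenomenon called \emph{asymptotic simplification}. Their analysis uses explicit solutions, which are specific to $m+q=2$, and intersection comparison, which is a one-dimensional or radial tool. For $m+q\neq2$, both the extinction rate and the behavior near the extinction time are pointed out as an open problem by Iagar and Lauren\c{c}ot \cite{IL23} and by Iagar, Lauren\c{c}ot and S\'anchez \cite{ILS22} in their study of the weighted absorption $|x|^\sigma u^q$, and again in the recent work \cite{IM26}. We solve this problem here.

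\medskip

\noindent\textbf{Main results.} The statements are simplest in terms of
$$
w:=\frac{u^{1-q}}{1-q},
$$
which equals $T-t$ for solutions that are constant in space. We begin with the rate.

\begin{theorem}[Extinction rate]\label{th.rate}
Assume \eqref{range} and let $u_0\in L^\infty_+(\real^N)$, $u_0\not\equiv0$. There is $C>0$ such that
$$
T-t\leq\|w(t)\|_\infty\leq T-t+C(T-t)^{(m-q)/(1-q)},\qquad t\in[T/2,T].
$$
In particular, $\|u(t)\|_\infty\sim[(1-q)(T-t)]^{1/(1-q)}$ as $t\to T$.
\end{theorem}

The exponent of the error is optimal, see Section~\ref{sec.stab}. We next define the \emph{extinction set}
$$
E:=\{a\in\real^N:\ u(t_i,x_i)>0\ \text{for some sequence}\ (t_i,x_i)\to(T,a)\}.
$$
It is closed, and it is compact and non-empty when $u_0$ tends to zero at infinity. Our central result describes the solution and its interface near any point of $E$.

\begin{theorem}[Extinction profiles]\label{th.prof}
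Assume \eqref{range}, let $u_0\in L^\infty_+(\real^N)$ be non-constant, and let $a\in E$. There are an even integer $k\geq2$, a non-negative homogeneous polynomial $P\not\equiv0$ of degree $k$, and positive constants $C$, $\eps$, $\varrho$ such that, on $[T-\varrho,T]\times B(a,\varrho)$,
\begin{equation}\label{twosided}
\big(T-t-P(x-a)-C\mathcal R\big)_+\leq w(t,x)\leq\big(T-t-P(x-a)+C\mathcal R\big)_+,
\end{equation}
where $\mathcal R:=(T-t)^{1+\eps}+|x-a|^{k+\eps}$. In particular, locally uniformly in $\xi\in\real^N$,
$$
\lim_{t\to T}(T-t)^{-1/(1-q)}u\big(t,a+(T-t)^{1/k}\xi\big)=\big[(1-q)(1-P(\xi))_+\big]^{1/(1-q)}.
$$
\end{theorem}

The pair $(k,P)$ is determined by this limit, and we call $P$ the \emph{extinction polynomial} of $u$ at $a$. When $P$ is positive away from the origin, \eqref{twosided} locates the interface near $a$ at $P(x-a)=(T-t)\big[1+O\big((T-t)^{\eps/k}\big)\big]$. Asymptotic simplification thus holds throughout \eqref{range}, whatever the sign of $m+q-2$, and there is no logarithmic correction. The list of profiles cannot be shortened.

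\begin{theorem}[All profiles occur]\label{th.real}
Assume \eqref{range} and let $P\not\equiv0$ be a non-negative homogeneous polynomial of degree $k\geq2$. There is a non-constant $u_0\in L^\infty_+(\real^N)$ such that $0\in E$ and the extinction polynomial at $0$ is $P$. Unless $P$ is a degenerate quadratic form, $u_0$ can be chosen continuous and compactly supported, with $E=\{0\}$.
\end{theorem}

The last two results concern the size of $E$ and the stability of the quadratic profiles.

\begin{theorem}[Extinction set]\label{th.set}
Assume \eqref{range} and let $u_0\in L^\infty_+(\real^N)$ be non-constant. Then $E$ is countably $(N-1)$-rectifiable and $\mathcal H^{N-1}(E\cap B(0,R))<\infty$ for all $R>0$. In particular, $E$ is finite when $N=1$ and $u_0$ tends to zero at infinity.
\end{theorem}

The dimension $N-1$ is attained by solutions depending on a single space variable. We say that the extinction is \emph{ellipsoidal} if $E$ is a single point and the extinction polynomial is a positive definite quadratic form.

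\begin{theorem}[Stability]\label{th.stab}
Assume \eqref{range} and let $u_0\not\equiv0$ be non-negative, continuous and tend to zero at infinity.

(a) If $u_0$ is radially symmetric and non-increasing, then $E=\{0\}$ and $P(x)=\lambda|x|^2$ for some $\lambda>0$.

(b) If the extinction is ellipsoidal for $u_0$, then it is ellipsoidal for all initial conditions in a neighborhood of $u_0$ in $L^\infty_+(\real^N)$, and the extinction time, point and polynomial are continuous at $u_0$.
\end{theorem}

Together with Theorem~\ref{th.real}, this shows that supports need not become round: there are open sets of initial conditions whose supports collapse as non-spherical ellipsoids. We do not know whether ellipsoidal extinction is generic, and weighted absorptions are not considered here.

Let us explain the proofs. The starting point is the one-sided estimate $\Delta u^m\geq-C(T-t)^{(m-1)/(1-q)}u^q$. Its proof combines the idea of Aronson and B\'enilan \cite{AB79} with an auxiliary function of the type used in \cite{FM85,FH87}. This estimate gives the rate and, through the mean value inequality, forces $u$ to be almost flat near an extinction point. The main obstacle is then the free boundary, for which no regularity is available. We avoid it by observing that a truncation of the deviation from the flat solution solves a \emph{linear heat equation with a bounded potential in the whole space}. The frequency function of Poon \cite{Po96} then excludes vanishing of infinite order, and barriers carry the resulting expansion up to the interface.

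Several tools come from the theory of blow-up for the semilinear heat equation. There, Vel\'azquez \cite{Ve93a,Ve93b} obtained the counterparts of Theorems~\ref{th.prof} and~\ref{th.set} by expansions in Hermite polynomials, and profiles are constructed by topological shooting in \cite{BK94} and, for some degenerate polynomials, in \cite{MZ22}. The covering argument in Section~\ref{sec.set} is in the spirit of Naber and Valtorta \cite{NV17}.

\section{Proof of Theorem~\ref{th.rate}}\label{sec.rate}

\subsection{Notation and basic properties}

We set
$$
\gamma:=\frac{m-1}{1-q},\quad \beta:=\frac{1+\gamma}{2}>\frac12,\quad \nu:=\frac1{1+\gamma},\quad p:=\frac{m}{1-q},\quad \kappa:=m(1-q)^\gamma .
$$
On its positivity set $u$ is smooth and
\begin{equation}\label{eqw}
\partial_tw=\kappa w^\gamma\Big(\Delta w+(p-1)\frac{|\nabla w|^2}{w}\Big)-1=\frac\kappa p\,w^{1+\gamma-p}\Delta w^p-1.
\end{equation}
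The equation is invariant under translations and under the rescaling
\begin{equation}\label{resc}
w\longmapsto M^{-1}w(Mt,M^\beta x),\qquad M>0.
\end{equation}
A constant is called \emph{uniform} if it depends only on $N$, $m$, $q$, an upper bound for $\|u_0\|_\infty$ and a positive lower bound for $T$. We use the following standard facts.

\medskip

\noindent\textbf{(P1)} The Cauchy problem for \eqref{eq1} has a unique non-negative bounded weak solution, and the comparison principle holds for bounded weak sub- and supersolutions, in $\real^N$ and in balls. See \cite{VW94}, or \cite[Section~2]{ILS22}, where the proof also applies without the weight.

\smallskip

\noindent\textbf{(P2)} Non-negative bounded weak solutions to $\partial_tu=\Delta u^m+f$ with $f$ bounded have, for $t\geq t_1>0$, a modulus of continuity depending only on $N$, $m$, $t_1$, $\|u\|_\infty$ and $\|f\|_\infty$. If $u(0)$ is uniformly continuous, this holds up to $t=0$, with a modulus depending also on that of $u(0)$ \cite{DB83,Sa83}.

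\smallskip

\noindent\textbf{(P3)} Let $u_i$ be non-negative, uniformly bounded solutions to $\partial_tu_i=\Delta u_i^m-g_i(u_i)$, where $g_i(z)\to z^q$ locally uniformly on $[0,\infty)$. If the $u_i(0)$ are uniformly continuous and converge uniformly to $u_0$, then $u_i\to u$ uniformly on $[0,t_1]\times\real^N$ for every $t_1>0$.

\medskip

The last property follows from the first two. Indeed, for any sequence $(x_i)$, the translates $u_i(\cdot,x_i+\cdot)$ and $u(\cdot,x_i+\cdot)$ converge locally uniformly, along a subsequence, to two solutions to \eqref{eq1} with the same initial condition, and these coincide.

\subsection{A one-sided estimate}

\begin{proposition}\label{prop.AB}
For $t\in(0,T)$, set $M(t):=\|w(t)\|_\infty$ and
$$
I(t):=\gamma\int_0^t\frac{dt'}{M(t')},\qquad\zeta(t):=\frac1{e^{I(t)}-1}.
$$
Then $\partial_tw\geq-1-\zeta$ in $\mathcal D'((0,T)\times\real^N)$, and $\Delta u^m(t)\geq-\zeta(t)u^q(t)$ in $\mathcal D'(\real^N)$ for every $t\in(0,T)$.
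\end{proposition}

\begin{proof}
We may assume that $u_0$ is uniformly continuous; otherwise we start from a positive time and let it tend to zero. For $\eps\in(0,1)$, let $g(z):=z(z^m+\eps)^{-(1-q)/m}$ and let $U$ solve $\partial_tU=\Delta U^m-g(U)$, where $U(0)$ is smooth with bounded derivatives and $u_0+\eps\leq U(0)\leq u_0+2\eps$. Since $g(z)/z$ is bounded, $U$ is bounded away from zero on $[0,T]\times\real^N$, and it is smooth there with bounded derivatives \cite{LSU}.

The operator $\mathcal Lh:=\partial_th-\Delta(mU^{m-1}h)+g'(U)h$ annihilates $\partial_tU$. Moreover, $mU^{m-1}g(U)=G(U^m)$ with $G(z):=mz(z+\eps)^{-(1-q)/m}$. The function $G$ is concave because $0<(1-q)/m<1$, and $G'(U^m)=g'(U)+(m-1)g(U)/U$. Hence
$$
\mathcal Lg(U)=\big(g'(U)-G'(U^m)\big)\Delta U^m-G''(U^m)|\nabla U^m|^2\geq-(m-1)\frac{g(U)}{U}\Delta U^m.
$$
Define
$$
I_\eps(t):=(m-1)\int_0^t\big(\|U(t')\|_\infty^m+\eps\big)^{-(1-q)/m}dt',\qquad K:=\frac1{1-e^{-I_\eps}},
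$$
so that $K'=-K(K-1)I_\eps'$ and $(m-1)g(U)/U\geq I_\eps'$. The function
$$
J:=\partial_tU+Kg(U)=\Delta U^m+(K-1)g(U)
$$
then satisfies
$$
\mathcal LJ+(m-1)K\frac{g(U)}{U}J\geq g(U)\Big[K'+K(K-1)(m-1)\frac{g(U)}U\Big]\geq0.
$$
As $K(t)\to\infty$ when $t\to0$, we have $J\geq0$ for small times, hence on $(0,T)\times\real^N$ by the maximum principle. Since $g(U)\leq U^q$, we obtain $U^{-q}\partial_tU\geq-K$ and $\Delta U^m\geq-(K-1)U^q$. By (P3), $U\to u$ uniformly as $\eps\to0$. Thus $I_\eps\to I$ locally uniformly on $[0,T)$, and both inequalities pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.rate}]
Comparison with solutions that are constant in space shows that $M$ is non-increasing and that $T\leq t+M(t)$, which is the lower bound. By Proposition~\ref{prop.AB}, $M$ is locally Lipschitz on $(0,T)$ with $M'\geq-1-\zeta$. Since $M(t)\to0$ as $t\to T$ by (P2),
\begin{equation}\label{Mint}
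M(t)\leq\int_t^T(1+\zeta(t'))\,dt'.
\end{equation}
For $t\geq T/2$ we have $\zeta(t)\leq\zeta(T/2)\leq2M(0)/(\gamma T)$, whence $M(t)\leq C(T-t)$. Furthermore,
$$
\frac{\zeta'}{\zeta}=-\frac{\gamma(1+\zeta)}{M}\leq\gamma\frac{M'}{M},
$$
so that $\zeta M^{-\gamma}$ is non-increasing. As $M(T/2)\geq T/2$, we conclude that
\begin{equation}\label{zeta}
\zeta(t)\leq CM(t)^\gamma\leq C(T-t)^\gamma,\qquad t\in[T/2,T).
\end{equation}
Inserting \eqref{zeta} in \eqref{Mint} gives the upper bound, since $1+\gamma=(m-q)/(1-q)$. All the constants are uniform.
\end{proof}

\section{Proof of Theorem~\ref{th.prof}}\label{sec.prof}

We first study the solution at the diffusive scale $|x-a|\sim(T-t)^\beta$, which is much smaller than the size of the support, and then extend the result up to the interface. The first two subsections contain tools which are also used in Section~\ref{sec.real}.

\subsection{Comparison with the differential equation}

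Set $\Psi(x):=\exp\sqrt{1+|x|^2}$, so that $e^{|x|}<\Psi\leq e^{1+|x|}$, $|\nabla\Psi|\leq\Psi$ and $0\leq\Delta\Psi\leq(N+1)\Psi$.

\begin{lemma}\label{lem.bar}
There is $C_0=C_0(N,m,q)$ with the following property. Assume that $w(t_0)\leq M$, and let $b\in[0,M]$, $\eps>0$ and $x_1\in\real^N$.

(a) If $w(t_0,x)\leq b+\eps e^{|x-x_1|/M^\beta}$ in $\real^N$, then $w(t,x_1)\leq(b-(t-t_0)+C_0\eps)_+$ for $t\geq t_0$.

(b) If $w(t_0,x)\geq b-\eps e^{|x-x_1|/M^\beta}$ in $\real^N$, then $w(t,x_1)\geq(b-(t-t_0)-C_0\eps)_+$ for $t\geq t_0$.
\end{lemma}

\begin{proof}
By \eqref{resc} we may assume that $M=1$, $t_0=0$ and $x_1=0$, and by comparison that $w(0)$ is uniformly continuous. Let $\Lambda:=\kappa(N+p)+1$ and $Y:=\eps e^{\Lambda t}\Psi$.

(b) The function $W:=b-t-Y$ is a subsolution to \eqref{eqw} where it is positive, since $W\leq1$ and $p>1$. As $W_+^p$ is $C^1$-smooth, $[(1-q)W_+]^{1/(1-q)}$ is a weak subsolution to \eqref{eq1}. Hence $w\geq W_+$, which gives the claim for $t\leq1$. For $t\geq1$ it is trivial.

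(a) Let $W:=b-t+Y$ for $t\in[0,b]$. Then $W\geq Y>0$, $W(0)>w(0)$, and $W\to\infty$ as $|x|\to\infty$. At a first contact point we would have $0<W=w\leq1$, and \eqref{eqw} would give
$$
\Lambda Y\leq\kappa\Big(\Delta Y+(p-1)\frac{|\nabla Y|^2}{Y}\Big)\leq\kappa(N+p)Y,
$$
which is impossible. Thus $w<W$ on $[0,b]\times\real^N$. This proves the claim for $t\leq b$ and shows that $w(b,x)\leq\min\{1,e^{\Lambda+1}\eps e^{|x|}\}$.

For $t\geq b$ we use a supersolution of the type introduced in \cite{EK79}, defined by
$$
Z^p:=\Big(h-\frac{t-b}2\Big)_+^p+(c_0|x|)^{p/\beta}.
$$
Since $p/\beta>2$, we have $\partial_tZ\geq-1/2$ and $\Delta Z^p\leq Cc_0^2Z^{p-1-\gamma}$. By the second form of \eqref{eqw}, $Z$ defines a supersolution if $c_0=c_0(N,m,q)$ is small. With $h:=e^{\Lambda+1+1/c_0}\eps$, we have $Z(b)\geq w(b)$ in $B(0,1/c_0)$ and $Z\geq1\geq w$ on its boundary. Therefore $w(t,0)\leq(h-(t-b)/2)_+\leq(b-t+2h)_+$.
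\end{proof}

\subsection{A linear equation in the whole space}

In this subsection, $T$ is not necessarily the extinction time and $a\in\real^N$ is arbitrary. For $t<T$ we introduce the variables
\begin{equation}\label{var}
s:=T-t,\qquad r:=\sqrt{\kappa\nu}\,s^\beta,\qquad\tau:=-2\ln r,\qquad y:=\frac{x-a}r .
\end{equation}
Thus $r=e^{-\tau/2}$, $dt/d\tau=\nu s$, and $s$ is a constant multiple of $e^{-\nu\tau}$. We pass freely between $t$, $s$, $r$ and $\tau$, and use the same index for corresponding values. We write $\jp y:=1+|y|$.

Let $L:=\Delta-\frac12y\cdot\nabla$ and $d\mu:=(4\pi)^{-N/2}e^{-|y|^2/4}dy$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. The operator $L$ is self-adjoint in $L^2(\mu)$. Its eigenvalues are $-j/2$, $j\geq0$, and the corresponding eigenspaces consist of Hermite polynomials:
$$
\mathcal E_j=\{e^{-\Delta}P:\ P\text{ is a homogeneous polynomial of degree }j\}.
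$$
We denote by $\Pi_j$ the orthogonal projection on $\mathcal E_0\oplus\dots\oplus\mathcal E_j$, and recall Mehler's formula
\begin{equation}\label{mehler}
e^{hL}f(y)=\int_{\real^N} f\big(e^{-h/2}y+\sqrt{1-e^{-h}}\,z\big)\,d\mu(z).
\end{equation}

Fix a non-increasing $\Gamma\in C^\infty([0,\infty))$ which is constant on $[0,1/4]$ and satisfies $\Gamma(F)=1-F$ for $F\geq1/2$. We define
$$
F(\tau,y):=\Big(\frac{w(t,x)}{s}\Big)^p,\qquad\phi(\tau,y):=\frac sp\,\Gamma(F(\tau,y)).
$$
The function $\phi$ is a substitute for $s-w$ which does not see the free boundary. If $w\leq2s$, then
\begin{equation}\label{phiw}
C^{-1}|s-w|\leq|\phi|\leq C|s-w|,\qquad|s-w-\phi|\leq C\phi^2/s.
\end{equation}

\begin{lemma}\label{lem.lin}
Let $t_0\leq t_1<T$ and let $u$ be a solution with $w\leq2s$ on $[t_0,t_1]\times\real^N$. Assume one of the following conditions:

(i) $u$ is also a solution with $w\leq2s$ on $[T-2s_0,t_0]\times\real^N$;

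(ii) $w(t_0)$ is continuous, and on its positivity set it is smooth with $r_0^j|D^jw(t_0)|\leq C_js_0$ for all $j\geq1$.

\noindent Then $\phi$ is smooth, all the $y$-derivatives of $\phi/s$ are bounded, and
\begin{equation}\label{lin}
\partial_\tau\phi=L\phi+V\phi\qquad\text{in }[\tau_0,\tau_1]\times\real^N,
\end{equation}
where, for every $\theta\in(0,1)$,
\begin{equation}\label{Vbound}
|V|\leq C,\qquad|V(\tau,y)|\leq C_\theta\Big(\frac1s\int_{B(y,1)}|\phi(\tau,z)|\,dz\Big)^\theta.
\end{equation}
The constants depend only on $N$, $m$, $q$, $\theta$ and, in case (ii), on the $C_j$.
\end{lemma}

\begin{proof}
Consider a point where $F\geq1/8$ and rescale around it by \eqref{resc} with $M=s$. The rescaled solution is bounded by $4$, either on a backward time interval of unit length or back to its initial time, where (ii) applies. By (P2), it is bounded away from zero in a backward cylinder of fixed size, intersected with its domain. The equation is uniformly parabolic there, and the classical estimates \cite{LSU} bound all derivatives. Since $\Gamma$ is constant on $[0,1/4]$, the function $v:=\Gamma(F)$ is smooth everywhere, and its $y$-derivatives are bounded, as is $\partial_\tau v-Lv=\nu s\,\partial_tv-r^2\Delta_xv$.

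Where $F>0$, it follows from \eqref{eqw} that
$$
\partial_\tau F-LF=(F^{\gamma/p}-1)\Delta F+\nu p\big(F-F^{1-1/p}\big).
$$
On $\{F>1/2\}$ we have $v=1-F$ and $p(F-F^{1-1/p})=-v+O(v^2)$, so that
$$
|\partial_\tau v-Lv-\nu v|\leq C|v|\big(|v|+|\Delta v|\big).
$$
This inequality also holds on $\{F\leq1/2\}$, where $v\geq1/2$ and the left-hand side is bounded. As $\phi=sv/p$, we obtain \eqref{lin} with $|V|\leq C(|v|+|\Delta v|)$. Finally, \eqref{Vbound} follows from the interpolation inequality $\|v\|_{C^2}\leq C\|v\|_{L^1}^\theta\|v\|_{C^j}^{1-\theta}$ on unit balls, which is valid for $j$ large enough.
\end{proof}

The same proof shows that \eqref{lin} holds for any bounded solution, with a potential which is bounded as long as $t$ stays in a compact subset of $(0,T)$. The next lemma turns bounds in $L^2(\mu)$ into pointwise bounds.

\begin{lemma}\label{lem.point}
Let $\lambda>0$ and let $\chi$ be a solution with polynomial growth to $\partial_\tau\chi=L\chi+V\chi+g$ on $[\tau_0,\tau_1]\times\real^N$. Assume that $|V|\leq A$ and
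$$
\|\chi(\tau)\|\leq Ae^{-\lambda\tau},\qquad|g(\tau,y)|\leq Ae^{-\lambda\tau}\jp y^{A},\qquad|\chi(\tau_0,y)|\leq Ae^{-\lambda\tau_0}\jp y^{A}.
$$
Then $|\chi(\tau,y)|\leq Ce^{-\lambda\tau}\jp y^l$, where $C$ and $l$ depend only on $N$, $A$ and $\lambda$.
\end{lemma}

\begin{proof}
For $0\leq h\leq\tau-\tau_0$, the comparison principle gives
\begin{equation}\label{duh}
|\chi(\tau)|\leq e^{Ah}e^{hL}|\chi(\tau-h)|+\int_0^he^{Ah'}e^{h'L}|g(\tau-h')|\,dh'.
\end{equation}
By \eqref{mehler}, $e^{hL}\jp\cdot^A\leq C\jp\cdot^A$ for all $h\geq0$. By \eqref{mehler} and the Cauchy--Schwarz inequality, $|e^{hL}f(y)|\leq C\|f\|$ when $h\geq1$ and $|y|\leq e^{h/2}$. Given $(\tau,y)$, we choose $h:=\min\{1+2\ln\jp y,\tau-\tau_0\}$. In either case \eqref{duh} yields $|\chi(\tau,y)|\leq Ce^{(A+\lambda)h}e^{-\lambda\tau}\jp y^A$, and $e^h\leq e\jp y^2$.
\end{proof}

From now on, $l\geq1$ denotes an exponent which may increase from line to line.

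\subsection{Estimates at an extinction point}

In the remainder of this section, $T$ is the extinction time and $a\in E$. By Theorem~\ref{th.rate}, there is a uniform $s_0\in(0,T/4)$ such that $w\leq2s$ for $s\leq2s_0$, $r_0\leq1$ and $3C_0s_0^\gamma\leq1$. Lemma~\ref{lem.lin} then applies on $[\tau_0,\infty)$. We set
$$
\delta:=\frac{1-\nu}{N+4}\in\Big(0,\frac15\Big).
$$

\begin{lemma}\label{lem.flat}
There is a uniform constant $C$ such that, for $\tau\geq\tau_0$,
\begin{equation}\label{flat}
|V(\tau,y)|\leq Ce^{-\delta\tau}\jp y,\qquad\|\phi(\tau)\|\leq Ce^{-\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t\in[t_0,T)$ and set $\eps:=s^{1+\gamma}$ and $\ell:=(2s)^\beta$. We claim that there is $x_*\in\real^N$ with
\begin{equation}\label{xstar}
w(t,x_*)>s-3C_0\eps+\eps e^{|x_*-a|/\ell}.
\end{equation}
Otherwise $w(t,x)\leq s-3C_0\eps+2\eps e^{|x-x_1|/\ell}$ in $\real^N$ for every $x_1\in B(a,\ell\ln2)$. By Lemma~\ref{lem.bar}(a), $w$ then vanishes in this ball from the time $T-C_0\eps$ on, which contradicts $a\in E$.

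Theorem~\ref{th.rate} gives $w(t)\leq s+C\eps$, hence $F\leq1+C_1s^\gamma$. Together with \eqref{xstar}, it also shows that $y_*:=(x_*-a)/r$ satisfies $|y_*|\leq C$ and $F(\tau,y_*)\geq1-Cs^\gamma$. Moreover, by Proposition~\ref{prop.AB} and \eqref{zeta},
$$
\Delta_yF=\frac{r^2\Delta_xu^m}{[(1-q)s]^{p}}\geq-C\zeta(t)\geq-Cs^\gamma.
$$
The continuous function $h:=1+C_1s^\gamma-F(\tau)$ thus satisfies $h\geq0$, $h(y_*)\leq Cs^\gamma$ and $\Delta h\leq Cs^\gamma$. By the mean value inequality, its average over $B(y_*,R)$ is at most $Cs^\gamma(1+R^2)$. Since $|\phi|\leq Cs|1-F|$, we find
\begin{equation}\label{L1}
\int_{B(0,R)}|\phi(\tau,y)|\,dy\leq Cs^{1+\gamma}R^{N+2}\leq Ce^{-\tau}R^{N+2},\qquad R\geq1.
\end{equation}
The first bound in \eqref{flat} follows from \eqref{L1} and \eqref{Vbound} with $\theta=1/(N+4)$. For $\tau\geq\tau_0+1$, \eqref{duh} with $h=1$, \eqref{mehler} and \eqref{L1} give $|\phi(\tau,y)|\leq Ce^{-\tau}\jp y^{N+2}$, hence the second bound. For $\tau\leq\tau_0+1$ it follows from $|\phi|\leq Cs$.
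\end{proof}

\subsection{Finite order of vanishing}

\begin{lemma}\label{lem.freq}
Let $u_0$ be non-constant. Then $\phi(\tau)\neq0$ for $\tau\geq\tau_0$, and the frequency $\mathcal N:=\|\nabla\phi\|^2/\|\phi\|^2$ satisfies
\begin{equation}\label{freq}
\mathcal N(\tau)\leq C,\qquad\|V\phi(\tau)\|\leq Ce^{-\delta\tau}\|\phi(\tau)\|,\qquad\tau\geq\tau_0.
\end{equation}
The constant depends on $u$, but can be chosen independent of $a$ in a bounded subset of $E$.
\end{lemma}

\begin{proof}
Let $(\cdot,\cdot)$ be the scalar product of $L^2(\mu)$. As long as $\phi\neq0$, the function $f:=(L+\mathcal N)\phi$ is orthogonal to $\phi$, and \eqref{lin} gives
\begin{equation}\label{freq2}
\mathcal N'=-\frac{2(f,f+V\phi)}{\|\phi\|^2}\leq\frac{\|V\phi\|^2}{2\|\phi\|^2},\qquad\big|(\ln\|\phi\|)'+\mathcal N\big|\leq\frac{\|V\phi\|}{\|\phi\|}.
\end{equation}
Since $u_0$ is not constant, $\phi\neq0$ at some time $t\in(0,t_0)$. The potential is bounded from that time on, so \eqref{freq2} prevents $\phi$ from vanishing at a finite $\tau$.

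An integration by parts gives $\||y|\phi\|^2\leq16\|\nabla\phi\|^2+4N\|\phi\|^2$. Hence, by \eqref{flat},
$$
\|V\phi\|^2\leq Ce^{-2\delta\tau}(1+\mathcal N)\|\phi\|^2,\qquad\mathcal N'\leq Ce^{-2\delta\tau}(1+\mathcal N).
$$
Thus $1+\mathcal N(\tau)\leq C(1+\mathcal N(\tau_0))$, and \eqref{freq} follows. The last statement holds because $\mathcal N(\tau_0)$ is a continuous function of $a$.
\end{proof}

\begin{proposition}\label{prop.inner}
Let $u_0$ be non-constant. There are an integer $k\geq2$, $H\in\mathcal E_k\setminus\{0\}$ and $C_*>0$ such that
\begin{equation}\label{inner}
\|H\|\leq C_*,\qquad\|\phi(\tau)-e^{-k\tau/2}H\|\leq C_*e^{-(k/2+\delta)\tau},\qquad\tau\geq\tau_0.
\end{equation}
In addition, \eqref{inner} always holds with $k=2$, a uniform constant $C_*$, and some $H\in\mathcal E_2$ which may be zero.
\end{proposition}

\begin{proof}
Suppose that $\|V\phi\|\leq Ce^{-\lambda\tau}$, where $2\lambda>0$ is not an integer. In Duhamel's formula, we integrate the components in $\mathcal E_j$ from $\tau$ to infinity if $j<2\lambda$, and from $\tau_0$ to $\tau$ otherwise. This provides $H_j\in\mathcal E_j$ with $\|H_j\|\leq C$ and
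\begin{equation}\label{modes}
\Big\|\phi(\tau)-\sum_{j<2\lambda}e^{-j\tau/2}H_j\Big\|\leq Ce^{-\lambda\tau}.
\end{equation}
By Lemmas~\ref{lem.point} and~\ref{lem.flat}, $|\phi|\leq Ce^{-\tau}\jp y^l$, so that we can take $\lambda=1+\delta$ with uniform constants, and then $H_0=H_1=0$. This proves the last statement.

Let now $\lambda_*\geq1$ be the supremum of the exponents $\lambda$ such that $\|\phi\|=O(e^{-\lambda\tau})$. It is finite by \eqref{freq} and \eqref{freq2}. Owing to \eqref{freq}, \eqref{modes} holds for some $\lambda\in(\lambda_*,\lambda_*+\delta)$, and the $H_j$ cannot all vanish. If $k$ is the first index with $H_k\neq0$, then $\lambda_*=k/2$ and $\|\phi\|\leq Ce^{-k\tau/2}$. We conclude by using \eqref{freq} and \eqref{modes} again, with $\lambda=k/2+\delta$.
\end{proof}

\subsection{Interface behavior}

\begin{proposition}\label{prop.outer}
Assume that \eqref{inner} holds with $k\geq2$ and $H=e^{-\Delta}P\in\mathcal E_k$, possibly zero. Then \eqref{twosided} holds, and $C$, $\eps$, $\varrho$ depend only on $k$, $C_*$ and uniform constants.
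\end{proposition}

\begin{proof}
We take $a=0$. By \eqref{flat}, Lemma~\ref{lem.point} applies to $\chi=\phi-e^{-k\tau/2}H$, with $g=e^{-k\tau/2}VH$ and $\lambda=k/2+\delta$. Combining it with \eqref{phiw} and the inequality $k-\nu\geq k/2+\delta$, we get
\begin{equation}\label{inner2}
|s-w(t,ry)-r^kH(y)|\leq Cr^{k+2\delta}\jp y^l,\qquad t\in[t_0,T),\ y\in\real^N.
\end{equation}
Fix this $l$ and set $\vartheta:=2\delta/l$. Let $|x_1|\leq r^{1-\vartheta}$ and $y_1:=x_1/r$. Then $r^{2\delta}\jp y^l\leq C\jp{y-y_1}^l$ and $|H(y)-P(y_1)|\leq C\jp{y_1}^{k-1}\jp{y-y_1}^k$, so that
\begin{equation}\label{inner3}
|w(t,x)-s+P(x_1)|\leq Cr(r+|x_1|)^{k-1}e^{|x-x_1|/(2s)^\beta},\qquad x\in\real^N.
\end{equation}

Fix now $x_1$ with $|x_1|\leq r_0^{1-\vartheta}$. As long as $r^{1-\vartheta}\geq|x_1|$, we use \eqref{inner3} with $x=x_1$. Since $k\beta>1$, for $\eps\in(0,\vartheta)$ small enough we have
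$$
r(r+|x_1|)^{k-1}\leq C\big(r^{(k+\eps)/(1+\eps)}+|x_1|^{k+\eps}\big)\leq C\big(s^{1+\eps}+|x_1|^{k+\eps}\big),
$$
and \eqref{twosided} follows. Let next $t'$ be the time at which $r^{1-\vartheta}=|x_1|$. At that time, the factor in front of the exponential in \eqref{inner3} is at most $C|x_1|^{k+\vartheta}$. We apply both parts of Lemma~\ref{lem.bar} from the time $t'$, with $M=2(T-t')$ and
$$
b=w(t',x_1)=T-t'-P(x_1)+O(|x_1|^{k+\vartheta}).
$$
This gives \eqref{twosided} for $t\in[t',T]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.prof}]
Propositions~\ref{prop.inner} and~\ref{prop.outer} give \eqref{twosided} with $P\not\equiv0$. Since $w(T)\equiv0$, the lower bound at $t=T$ implies that $P(x)\geq-C|x|^{k+\eps}$ near the origin. By homogeneity $P\geq0$, and therefore $k$ is even.
\end{proof}

\section{Proof of Theorem~\ref{th.real}}\label{sec.real}

A degenerate quadratic form is, after a rotation, a positive definite form in fewer variables, and a solution in these variables is also a solution in $\real^N$. We may thus assume that $P$ is positive definite if $k=2$. We set
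$$
(\psi,n):=(P,2)\quad\text{if }k=2,\qquad(\psi,n):=(P+|x|^{k+2},k+2)\quad\text{if }k\geq4.
$$
In both cases $\psi$ is a polynomial of degree $n$, $\psi\geq c|x|^n$ for some $c>0$, and $k\leq n\leq2k-2$. We look for a solution such that $w$ is close to $(T-t-\psi)_+$, by a shooting method with finitely many parameters.

\subsection{A family of initial conditions}

We use the variables \eqref{var} with $a=0$ and a fixed $T$, which is not yet known to be an extinction time. The solutions start at $t_0=T-s_0$, where $s_0$ is small; a time translation brings $t_0$ to zero at the end. In this section, constants depend only on $N$, $m$, $q$ and $P$, and $o(\cdot)$ refers to the limit $s_0\to0$.

The polynomial $\Theta(t,\cdot):=e^{-r^2\Delta}\psi$ solves $\partial_t\Theta=\kappa s^\gamma\Delta\Theta$, which reads $\partial_\tau\Theta=L\Theta$ in the variables $(\tau,y)$. For $|x|\leq1$,
\begin{equation}\label{Theta}
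|D_x^j\Theta|\leq C(r+|x|)^{k-j}\quad(0\leq j\leq k),\qquad|\Theta-\psi|\leq Cr^2(r+|x|)^{k-2}.
\end{equation}
For a polynomial $Q$ of degree at most $n$ with $\|Q\|\leq e^{-\delta\tau_0}$, we consider the solution with
$$
w(t_0)=(s_0-\psi_Q)_+,\qquad\psi_Q(x):=\Theta(t_0,x)+r_0^nQ(x/r_0).
$$
Note that $|r_0^nQ(x/r_0)|\leq Cr_0^{2\delta}(r_0+|x|)^n$. Fix $k_*\in(k\nu,k)$ and set $\omega_0:=s_0^{1/k_*}$, so that $r_0^2=o(\omega_0^k)$ and $\omega_0^k=o(s_0)$. We use \eqref{Theta} and $n\leq2k-2$ for $|x|\leq1$, and $|\Theta-\psi|\leq Cr^2|x|^{n-2}$ for $|x|\geq1$, to obtain
\begin{equation}\label{psiQ}
\psi_Q\geq\psi/2\quad\text{for }|x|\geq\omega_0/2,\qquad|\psi_Q|\leq s_0/2\quad\text{for }|x|\leq\omega_0/2.
\end{equation}
Hence $w(t_0)\leq3s_0/2$, and $w(t_0)$ is supported in $B(0,Cs_0^{1/n})$. In this ball, for $j\geq1$,
$$
r_0^j|D^j\psi_Q|\leq Cr_0(r_0+|x|)^{k-1}\leq Cs_0^{\beta+(k-1)/n}\leq Cs_0,
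$$
so that condition (ii) of Lemma~\ref{lem.lin} is satisfied. Set $\chi:=\phi-\Theta$. Since $|\phi(\tau_0)-\psi_Q|\leq C\psi_Q^2/s_0$ and
\begin{equation}\label{gap}
k-\nu\geq n/2+1-\nu>n/2+2\delta,
\end{equation}
we have
\begin{equation}\label{chi0}
|\chi(\tau_0,y)-e^{-n\tau_0/2}Q(y)|\leq Ce^{-(n/2+2\delta)\tau_0}\jp y^{2n}.
\end{equation}

\subsection{A priori estimates}

In this subsection we assume that, for some $\tau_1\geq\tau_0$ and all $\tau\in[\tau_0,\tau_1]$,
\begin{equation}\label{boot}
\|Q\|\leq e^{-\delta\tau_0},\qquad\|w(t)\|_\infty\leq2s,\qquad\|\chi(\tau)\|\leq2e^{-(n/2+\delta)\tau}.
\end{equation}
All times are restricted to $[t_0,t_1]$, and the smallness required of $s_0$ does not depend on $Q$ or $\tau_1$.

\begin{lemma}\label{lem.ap1}
We have
$$
\|V\phi(\tau)\|\leq Ce^{-(n/2+2\delta)\tau},\qquad|s-w-\Theta|\leq Cr^{n+2\delta}\jp{x/r}^l.
$$
\end{lemma}

\begin{proof}
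Lemma~\ref{lem.point} with $\lambda=k/2$ gives $|\phi|\leq Ce^{-k\tau/2}\jp y^l$. Then \eqref{Vbound} gives $|V|\leq Ce^{-\theta(k/2-\nu)\tau}\jp y^l$. Taking $\theta$ close to one and using \eqref{gap}, we obtain
$$
|V\phi|+\phi^2/s\leq Ce^{-(n/2+2\delta)\tau}\jp y^l.
$$
It remains to apply Lemma~\ref{lem.point} to $\chi$, with zero potential, $g=V\phi$ and $\lambda=n/2+\delta$, and to use \eqref{phiw}.
\end{proof}

The next lemma shows that every point other than the origin is extinguished before the time $T$. Since $P$ may vanish in some directions, this needs a finer barrier than that of Lemma~\ref{lem.bar}.

\begin{lemma}\label{lem.ap2}
If $s_0$ is small, then $w\leq3s/2$. Moreover, there is $c_1>0$ such that, for $x_1\neq0$ and $\omega:=\min\{|x_1|,\omega_0\}$,
\begin{equation}\label{dead}
w(t,x_1)\leq(s-c_1\omega^n)_+\qquad\text{whenever }s\leq\omega^{k_*}.
\end{equation}
\end{lemma}

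\begin{proof}
For $|x|\leq r$, Lemma~\ref{lem.ap1} gives $w\leq s+Cr^k\leq3s/2$. Fix $x_1\neq0$. Let $t'$ be the first time not smaller than $t_0$ at which $r\leq\omega$, and let $t''\geq t_0$ be the time at which $s=\omega^{k_*}$. We have $r(t'')^2=o(\omega^k)$, so that $t''\geq t'$. We claim that $w(t,x_1)\leq3s/2$ for $t\in[t',t'']$ and that, for some $c_1>0$,
\begin{equation}\label{claim}
w(t'',x)\leq s(t'')-2c_1\omega^n,\qquad x\in B(x_1,\omega/2).
\end{equation}
Granting this, we apply Lemma~\ref{lem.bar}(a) from the time $t''$, with $M=2\omega^{k_*}$, $b=\omega^{k_*}-2c_1\omega^n$ and $\eps=M\exp(-\omega/(2M^\beta))$. Since $k_*\beta>1$, we have $\eps=o(\omega^n)$. This gives \eqref{dead} and completes the proof.

If $|x_1|\geq\omega_0$, then $t''=t_0$ and the claim follows from \eqref{psiQ}. Assume thus that $\omega=|x_1|<\omega_0$. Fix $\alpha\in(k_*/k,1)$ and consider the cylinder $\mathcal C:=[t',t'']\times\overline B(0,\omega^\alpha)$. In $\mathcal C$ we have $r\leq\omega$ and $(\omega+|x|)^k=o(s)$, so \eqref{Theta} gives
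\begin{equation}\label{ThetaC}
|\Theta|\leq\frac s2,\qquad|\Delta\Theta|\leq\frac s{\omega^2},\qquad|\Theta\Delta\Theta|+|\nabla\Theta|^2\leq C\omega^{2k-2}\Psi(x/\omega).
\end{equation}
We compare $w$ with $W:=s-\Theta+Y$, where $Y:=\eta(t)\Psi(x/\omega)$,
$$
\eta'=\Lambda\big(s^{\gamma-1}\omega^{2k-2}+s^\gamma\omega^{-2}\eta\big),\qquad\eta(t')=\omega^{n+\delta},
$$
and $\Lambda$ is a large constant. On the bottom of $\mathcal C$ we have $w\leq s-\Theta+C\omega^{n+2\delta}\Psi(x/\omega)<W$. This follows from Lemma~\ref{lem.ap1} if $t'>t_0$, and from the definition of $w(t_0)$ if $t'=t_0$. On the lateral boundary, $Y\geq\omega^{n+\delta}\exp(\omega^{\alpha-1})>2s$, so that $w<W$ there as well.

At a first contact point we would have $s/2\leq W=w\leq2s$ and $Y\leq3s/2$. By \eqref{eqw} and \eqref{ThetaC}, at this point
\begin{align*}
\partial_tY&\leq\kappa(s^\gamma-W^\gamma)\Delta\Theta+\kappa W^\gamma\Delta Y+CW^{\gamma-1}\big(|\nabla\Theta|^2+|\nabla Y|^2\big)\\
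&\leq Cs^{\gamma-1}\big[(|\Theta|+Y)|\Delta\Theta|+|\nabla\Theta|^2\big]+Cs^\gamma\omega^{-2}Y\\
&\leq C\big(s^{\gamma-1}\omega^{2k-2}+s^\gamma\omega^{-2}\eta\big)\Psi(x/\omega),
\end{align*}
with $C$ independent of $\Lambda$. Choosing $\Lambda>C$, we conclude that $w<W$ in $\mathcal C$.

Since $r(t')\leq\omega$, we have $\int_{t'}^Ts^\gamma dt\leq C\omega^2$ and $\int_{t'}^Ts^{\gamma-1}dt\leq C\omega^{2(1-\nu)}$. As $n\leq2k-2$, Gronwall's lemma gives $\eta\leq C\omega^{n+\delta}$. By \eqref{Theta},
$$
w\leq s-\psi+Cr^2\omega^{k-2}+C\omega^{n+\delta}\qquad\text{in }[t',t'']\times B(x_1,\omega/2).
$$
The right-hand side is at most $s+C\omega^k\leq3s/2$. At $t=t''$ we have $r^2\omega^{k-2}=o(\omega^n)$, and \eqref{claim} follows from $\psi\geq c|x|^n$.
\end{proof}

\subsection{The shooting argument}

\begin{proof}[Proof of Theorem~\ref{th.real}]
Let $\mathcal O$ be the set of pairs $(Q,\tau_1)$, with $\deg Q\leq n$ and $\tau_1\geq\tau_0$, for which all the inequalities in \eqref{boot} are strict on $[\tau_0,\tau_1]$. By (P3), $\mathcal O$ is relatively open, \eqref{boot} holds on $\overline{\mathcal O}$, and $\mathcal F(Q,\tau_1):=\Pi_n\chi(\tau_1)$ is continuous.

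We claim that any zero of $\mathcal F$ in $\overline{\mathcal O}$ belongs to $\mathcal O$. Indeed, $\partial_\tau\chi=L\chi+V\phi$. We integrate $\Pi_n\chi$ backward from $\tau_1$, where it vanishes, and $\chi-\Pi_n\chi$ forward from $\tau_0$. Lemma~\ref{lem.ap1}, \eqref{chi0} and $2\delta<1/2$ give
$$
\|\chi(\tau)\|\leq Ce^{-(n/2+2\delta)\tau},\qquad\tau\in[\tau_0,\tau_1],
$$
and then $\|Q\|\leq Ce^{-2\delta\tau_0}$ by \eqref{chi0}. Together with Lemma~\ref{lem.ap2}, this shows that the three inequalities in \eqref{boot} are strict if $s_0$ is small.

By homotopy invariance, the Brouwer degree at zero of $\mathcal F(\cdot,\tau_1)$ on $\{Q:(Q,\tau_1)\in\mathcal O\}$ does not depend on $\tau_1$. For $\tau_1=\tau_0$, \eqref{chi0} shows that this set is the ball $\|Q\|<e^{-\delta\tau_0}$ and that $e^{n\tau_0/2}\mathcal F(Q,\tau_0)=Q+O(e^{-2\delta\tau_0})$. The degree is therefore one, and $\mathcal F$ has a zero in $\mathcal O$ for every $\tau_1$. Letting $\tau_1\to\infty$ along a subsequence, we obtain a polynomial $Q$ for which \eqref{boot} holds on $[\tau_0,\infty)$.

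The corresponding solution vanishes at the time $T$ because $w\leq2s$, while $w(t,0)\geq s-Cr^k>0$ for $t<T$ by Lemma~\ref{lem.ap1}. Thus $T$ is its extinction time and $0\in E$. By \eqref{dead}, $E=\{0\}$. Finally, $e^{k\tau/2}\phi(\tau)\to e^{-\Delta}P$ in $L^2(\mu)$, so Propositions~\ref{prop.inner} and~\ref{prop.outer} show that the extinction polynomial is $P$.
\end{proof}

\section{Proof of Theorem~\ref{th.set}}\label{sec.set}

The proof is an induction on the degree of the Hermite polynomial which dominates $\phi$ at a given scale. We call a set rectifiable if, up to an $\mathcal H^{N-1}$-null set, it is contained in countably many Lipschitz graphs.

\subsection{Comparison between scales and between points}

Fix $R>0$ and set $E_0:=E\cap\overline B(0,R)$. The estimates \eqref{freq} hold with the same constant for all $a\in E_0$. We write $\phi_{a,r}$ for the function $\phi(\tau)$ centered at $a$, and set
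$$
\hat\phi_{a,r}:=\frac{\phi_{a,r}}{\|\phi_{a,r}\|},\qquad\rho_j(a,r):=\|\Pi_j\hat\phi_{a,r}\|^2\in[0,1].
$$
The quantities $X=\|\Pi_j\phi\|^2$ and $Y=\|\phi\|^2-X$ satisfy $X'\geq-jX-2\|V\phi\|\|\phi\|$ and $Y'\leq-(j+1)Y+2\|V\phi\|\|\phi\|$. Hence
\begin{equation}\label{logistic}
\partial_\tau\rho_j\geq\rho_j(1-\rho_j)-Ce^{-\delta\tau}.
\end{equation}
In particular, $\rho_j(a,r')\geq\rho_j(a,r)-Cr^{2\delta}$ for $r'\leq r$. Since $\rho_0(a,r')\to0$ as $r'\to0$ by Proposition~\ref{prop.inner}, and since $1-\rho_j\leq2\mathcal N/(j+1)$, there is an integer $j_*$ such that
\begin{equation}\label{ends}
\rho_0(a,r)\leq Cr^{2\delta},\qquad\rho_{j_*}(a,r)\geq1/2,\qquad a\in E_0,\ r\leq r_0.
\end{equation}

To compare different points, we use the transform $\mathcal Sf(z):=\int f(z+y)\,d\mu(y)$. It is bounded from $L^2(\mu)$ to $C^i(\overline B(0,2))$ for every $i$, and $\mathcal Se^{-\Delta}P=P$ for polynomials $P$. The derivatives of $\mathcal Sf$ at the origin are, up to normalization, the Hermite coefficients of $f$. Thus $\|\Pi_if\|$ is equivalent to $\sum_{i'\leq i}|D^{i'}\mathcal Sf(0)|$.

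Let $a,a'\in E_0$ be such that $z:=(a'-a)/r$ satisfies $|z|\leq2$. Then $\mathcal S\phi_{a',r}=\mathcal S\phi_{a,r}(z+\cdot)$, and \eqref{ends} gives $\|\phi_{a',r}\|\leq2\|\Pi_{j_*}\phi_{a',r}\|\leq C\|\phi_{a,r}\|$. Consequently,
\begin{equation}\label{twopoint}
|D^i\mathcal S\hat\phi_{a,r}(z)|\leq C\sqrt{\rho_i(a',r)},\qquad0\leq i\leq j_*.
\end{equation}

\subsection{The covering argument}

By \eqref{ends}, Theorem~\ref{th.set} follows from the case $j=j_*$, $\eta=1/2$ of the next result.

\begin{proposition}
Let $0\leq j\leq j_*$ and $\eta\in(0,1)$. There are $C,r_*>0$ with the following property. If $r\leq r_*$, if $G\subseteq E_0$ is contained in a ball of radius $r$, and if $\rho_j(\cdot,r)\geq\eta$ on $G$, then $G$ is rectifiable and $\mathcal H^{N-1}(G)\leq Cr^{N-1}$.
\end{proposition}

\begin{proof}
For $j=0$, the set $G$ is empty by \eqref{ends} if $r_*$ is small. Let $j\geq1$ and assume the result for $j-1$. We use small parameters $\eps_0$, $\eps$ and $r_*$, chosen in this order. Constants multiplying $\eps$ do not depend on them. We may split $G$ into a number of pieces which is bounded independently of $G$ and $r$.

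\medskip

\noindent\textbf{Step 1. Reduction to one polynomial.} By \eqref{logistic}, there is $\lambda=\lambda(\eta,\eps)\in(0,1)$ such that $\rho_j(a,r')\geq1-\eps^2$ for $a\in G$ and $r'\leq\lambda r$. Renaming $\lambda r$ as $r$ and splitting $G$, we assume that this holds for $r'\leq r$ and that $\operatorname{diam}G\leq r/11$. For $a\in G$, let
$$
r_a:=\sup\{r'\in(0,r]:\ \rho_{j-1}(a,r')\geq\eps^2\},\qquad\sup\emptyset:=0.
$$
Again by \eqref{logistic},
\begin{equation}\label{drop}
\rho_{j-1}(a,r')\geq\eps^2/2,\qquad0<r'\leq r_a.
\end{equation}
The induction hypothesis handles the points with $r_a=r$, and we remove them from $G$.

For $r'\in(r_a,r]$, the function $\hat\phi_{a,r'}$ is within $2\eps$ of its component in $\mathcal E_j$. By \eqref{lin} and \eqref{freq}, the direction of this component moves with speed at most $Ce^{-\delta\tau}$. After splitting $G$ according to this direction at the scale $r$, we find a single $H=e^{-\Delta}P\in\mathcal E_j$ with $\|H\|=1$ such that $\|\hat\phi_{a,r'}-H\|\leq C\eps$ for all $a\in G$ and $r'\in(r_a,r]$. Let $a,a'\in G$, $r'\in(r_a,r]$ and $z:=(a'-a)/r'$, with $|z|\leq2$. Then \eqref{twopoint} with $i=0$ and $i=j-1$ gives
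\begin{equation}\label{conf}
|P(z)|\leq C\eps,\qquad\text{and}\qquad|D^{j-1}P(z)|\leq C\eps\quad\text{if also }r_{a'}<r'.
\end{equation}

\medskip

\noindent\textbf{Step 2. A covering.} The function $d(x):=\inf_{a\in G}(r_a+|x-a|)$ is $1$-Lipschitz, and $d(a)\leq r_a<r$ on $G$. Let $G_0:=G\cap\{d=0\}$. By Vitali's lemma, there are points $a_i\in G\setminus G_0$ such that, with $d_i:=d(a_i)$, the balls $B(a_i,d_i/10)$ are disjoint and the balls $B(a_i,d_i/2)$ cover $G\setminus G_0$. On $G\cap B(a_i,d_i/2)$ we have $r_a\geq d(a)\geq d_i/2$. By \eqref{drop} and the induction hypothesis, this set is rectifiable with measure at most $Cd_i^{N-1}$. It remains to show that $G_0$ is rectifiable and that
\begin{equation}\label{pack}
\mathcal H^{N-1}(G_0)+\sum_id_i^{N-1}\leq Cr^{N-1}.
\end{equation}
Define $c_j>0$ by $\|e^{-\Delta}(c_jy_1^j)\|=1$. We distinguish two cases.

\medskip

\noindent\textbf{Case 1.} \emph{For some unit vector $\mathbf e$ and some choice of sign, $|P(z)\pm c_j(z\cdot\mathbf e)^j|\leq\eps_0$ on $\overline B(0,2)$.} Let $a'\neq a''$ belong to $G_0\cup\{a_i\}_i$. Then $|a'-a''|\geq(d(a')+d(a''))/10$, so that $r':=11|a'-a''|\in(d(a'),r]$. Hence there is $a\in G$ with $r_a+|a'-a|<r'$, and both $a'$ and $a''$ lie in $B(a,2r')$. By the first inequality in \eqref{conf},
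$$
|(a'-a'')\cdot\mathbf e|\leq2r'\Big(\frac{\eps_0+C\eps}{c_j}\Big)^{1/j}\leq\frac12|a'-a''|,
$$
provided $\eps_0$ and $\eps$ are small. Thus $G_0\cup\{a_i\}_i$ lies in a $1$-Lipschitz graph over $\mathbf e^\perp$; it has at most one point if $N=1$. Moreover, the balls of $\mathbf e^\perp$ with radii $d_i/20$ centered at the projections of the $a_i$ are disjoint. This proves \eqref{pack}.

\medskip

\noindent\textbf{Case 2.} \emph{There is no such vector.} The linear map $z\mapsto D^{j-1}P(z)$ has rank less than two only when $P$ depends on a single variable. By compactness, there are $\eps_1>0$, depending only on $\eps_0$, $j$ and $N$, and a two-dimensional subspace $\Sigma$ such that $|D^{j-1}P(z)|\geq\eps_1|\pi_\Sigma z|$, where $\pi_\Sigma$ is the orthogonal projection on $\Sigma$.

Let $\varrho\in(0,r]$, and let $a,a'\in G$ satisfy $\max\{r_a,r_{a'}\}<\varrho\leq|a-a'|$. The second inequality in \eqref{conf} with $r'=|a-a'|$ gives $|\pi_\Sigma(a-a')|\leq|a-a'|/2$ if $\eps$ is small. Projecting on $\Sigma^\perp$, we see that a $\varrho$-separated subset of $\{a\in G:r_a<\varrho\}$ has at most $C(r/\varrho)^{N-2}$ points. Therefore $\{d<\varrho\}$ is covered by $C(r/\varrho)^{N-2}$ balls of radius $2\varrho$. It follows that $\mathcal H^{N-1}(G_0)=0$, and that at most $C(r/\varrho)^{N-2}$ indices satisfy $d_i\in[\varrho/2,\varrho)$. Summing over $\varrho=r,r/2,r/4,\dots$ gives \eqref{pack}.
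\end{proof}

\section{Proof of Theorem~\ref{th.stab}}\label{sec.stab}

\begin{proof}[Proof of Theorem~\ref{th.stab}(a)]
The solution remains radially symmetric and non-increasing, so that $0\in E$ and $\phi(\tau)$ is radially non-decreasing. The same is then true of the non-constant polynomial $H$ given by Proposition~\ref{prop.inner}. Hence
$$
\int_{\real^N}(|y|^2-2N)H\,d\mu=2\int_{\real^N}y\cdot\nabla H\,d\mu>0.
$$
Since $|y|^2-2N\in\mathcal E_2$, we get $k=2$, and $P=\lambda|x|^2$ with $\lambda>0$ by symmetry. By \eqref{twosided}, the origin is isolated in $E$, and $E=\{0\}$ by monotonicity.
\end{proof}

In this situation, \eqref{inner2} at $y=0$ gives $w(t,0)=s+2N\lambda\kappa\nu s^{1+\gamma}+o(s^{1+\gamma})$. The exponent of the error in Theorem~\ref{th.rate} is therefore optimal.

\begin{proof}[Proof of Theorem~\ref{th.stab}(b)]
Let $E=\{a\}$, let $P$ be the extinction polynomial, and let $u_{0,i}\to u_0$ in $L^\infty_+(\real^N)$. We compare the corresponding solutions $u_i$ with those starting from $(u_0\pm\|u_{0,i}-u_0\|_\infty)_+$ and deduce from (P3) that $u_i\to u$ uniformly on bounded time intervals. Their extinction times satisfy $\liminf T_i\geq T$ and $T_i\leq T+\|w_i(T)\|_\infty$, so that $T_i\to T$. By Lemma~\ref{lem.bar}(a) with $b=0$, for large $i$ the supports of $u_i(t)$, $t\geq T/2$, lie in a fixed ball. The extinction sets $E_i$ are thus non-empty and uniformly bounded.

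Pick any $a_i\in E_i$. By the last statement of Proposition~\ref{prop.inner} and by Proposition~\ref{prop.outer}, $w_i$ satisfies \eqref{twosided} at $(T_i,a_i)$ with $k=2$, with bounded quadratic forms $P_i$, and with $C$, $\eps$, $\varrho$ independent of $i$. If $(a',P')$ is a cluster point of $(a_i,P_i)$, then $w$ satisfies \eqref{twosided} at $(T,a')$ with the form $P'$. The lower bound shows that $a'\in E$, so that $a'=a$, and then $P'=P$.

Consequently, $(a_i,P_i)\to(a,P)$ for every choice of $a_i\in E_i$. In particular, the diameter of $E_i$ tends to zero, and $P_i(x)\geq c|x|^2$ with a fixed $c>0$ for large $i$. The upper bound in \eqref{twosided} now shows that $a_i$ is the only point of $E_i$ in a ball around $a_i$ whose radius does not depend on $i$. Therefore $E_i=\{a_i\}$ for large $i$, with extinction polynomial $P_i$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB79} D. G. Aronson and Ph. B\'enilan, \emph{R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\real^N$}, C. R. Acad. Sci. Paris S\'er. A-B, \textbf{288} (1979), 103--105.

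\bibitem{BK94} J. Bricmont and A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity, \textbf{7} (1994), 539--575.

\bibitem{CMM95} X.-Y. Chen, H. Matano and M. Mimura, \emph{Finite-point extinction and continuity of interfaces in a nonlinear diffusion equation with strong absorption}, J. Reine Angew. Math., \textbf{459} (1995), 1--36.

\bibitem{DB83} E. DiBenedetto, \emph{Continuity of weak solutions to a general porous medium equation}, Indiana Univ. Math. J., \textbf{32} (1983), 83--118.

\bibitem{EK79} L. C. Evans and B. F. Knerr, \emph{Instantaneous shrinking of the support of nonnegative solutions to certain nonlinear parabolic equations and variational inequalities}, Illinois J. Math., \textbf{23} (1979), 153--166.

\bibitem{FV01} R. Ferreira and J. L. V\'azquez, \emph{Extinction behaviour for fast diffusion equations with absorption}, Nonlinear Anal., \textbf{43} (2001), 943--985.

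\bibitem{FH87} A. Friedman and M. A. Herrero, \emph{Extinction properties of semilinear heat equations with strong absorption}, J. Math. Anal. Appl., \textbf{124} (1987), 530--546.

\bibitem{FM85} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J., \textbf{34} (1985), 425--447.

\bibitem{GV94} V. A. Galaktionov and J. L. V\'azquez, \emph{Extinction for a quasilinear heat equation with absorption. I. Technique of intersection comparison; II. A dynamical systems approach}, Comm. Partial Differential Equations, \textbf{19} (1994), 1075--1106 and 1107--1137.

\bibitem{Gr92} R. E. Grundy, \emph{The asymptotics of extinction in nonlinear diffusion reaction equations}, J. Austral. Math. Soc. Ser. B, \textbf{33} (1992), 414--429.

\bibitem{HV92} M. A. Herrero and J. J. L. Vel\'azquez, \emph{Approaching an extinction point in one-dimensional semilinear heat equations with strong absorption}, J. Math. Anal. Appl., \textbf{170} (1992), 353--381.

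\bibitem{IL18} R. G. Iagar and Ph. Lauren\c{c}ot, \emph{Optimal extinction rates for the fast diffusion equation with strong absorption}, arXiv:1711.07237.

\bibitem{IL23} R. G. Iagar and Ph. Lauren\c{c}ot, \emph{Eternal solutions to a porous medium equation with strong nonhomogeneous absorption. Part I: Radially non-increasing profiles}, arXiv:2310.07270.

\bibitem{ILS22} R. G. Iagar, Ph. Lauren\c{c}ot and A. S\'anchez, \emph{Self-similar shrinking of supports and non-extinction for a nonlinear diffusion equation with spatially inhomogeneous strong absorption}, arXiv:2204.09307.

\bibitem{IM26} R. G. Iagar and D.-R. Munteanu, \emph{A porous medium equation with dominating weighted absorption: three types of self-similar solutions}, arXiv:2609.20397.

\bibitem{Ka74} A. S. Kalashnikov, \emph{The propagation of disturbances in problems of non-linear heat conduction with absorption}, USSR Comput. Math. Math. Phys., \textbf{14} (1974), 70--85.

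\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., Providence, 1968.

\bibitem{MZ22} F. Merle and H. Zaag, \emph{On degenerate blow-up profiles for the subcritical semilinear heat equation}, arXiv:2205.06795.

\bibitem{NV17} A. Naber and D. Valtorta, \emph{Volume estimates on the critical sets of solutions to elliptic PDEs}, Comm. Pure Appl. Math., \textbf{70} (2017), 1835--1897.

\bibitem{Po96} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations, \textbf{21} (1996), 521--539.

\bibitem{Sa83} P. E. Sacks, \emph{Continuity of solutions of a singular parabolic equation}, Nonlinear Anal., \textbf{7} (1983), 387--409.

\bibitem{VW94} J. L. V\'azquez and M. Walias, \emph{Existence and uniqueness of solutions of diffusion-absorption equations with general data}, Differential Integral Equations, \textbf{7} (1994), 15--36.

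\bibitem{Ve93a} J. J. L. Vel\'azquez, \emph{Classification of singularities for blowing up solutions in higher dimensions}, Trans. Amer. Math. Soc., \textbf{338} (1993), 441--464.

\bibitem{Ve93b} J. J. L. Vel\'azquez, \emph{Estimates on the $(n-1)$-dimensional Hausdorff measure of the blow-up set for a semilinear heat equation}, Indiana Univ. Math. J., \textbf{42} (1993), 445--476.

\end{thebibliography}

\end{document}
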